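\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{a4wide}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\hn}{{\mathcal H}^{N-1}}
\newcommand{\Es}{{\mathcal E}}
\newcommand{\Us}{{\mathcal U}}
\newcommand{\Vs}{{\mathcal V}}
\newcommand{\Om}{\Omega}
\newcommand{\Omb}{\overline{\Omega}}
\newcommand{\dD}{\partial_D\Omega}
\newcommand{\dN}{\partial_N\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\weak}{\rightharpoonup}
\newcommand{\tsub}{\mathrel{\tilde\subset}}
\newcommand{\res}{\mathbin{\llcorner}}
\newcommand{\supp}{\operatorname{supp}}

\title[Ambrosio-Tortorelli approximation in linearized elasticity]
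{AMBROSIO-TORTORELLI APPROXIMATION OF QUASI-STATIC CRACK GROWTH IN LINEARIZED ELASTICITY IN ANY DIMENSION}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that quasi-static evolutions for the Ambrosio-Tortorelli functional of linearized elasticity converge, along a subsequence and at every time, to a quasi-static growth of brittle fractures. The dimension is arbitrary and no bound on the displacements is assumed. In particular, the Francfort-Marigo model has a solution in three-dimensional linearized elasticity.
\end{abstract}
\maketitle
{\small \tableofcontents}

\section{Introduction}

In the model of brittle fracture of Francfort and Marigo \cite{FM}, a linearly elastic body $\Om\subseteq\R^3$ with crack $\Gamma$ and displacement $u$ has the energy
\begin{equation}\label{griffith}
\int_{\Om}\C e(u):e(u)\,dx+{\mathcal H}^2(\Gamma),
\end{equation}
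where $e(u)$ is the symmetrized gradient and $\C$ is the elasticity tensor. A displacement $g(t)$ is imposed on a part $\dD$ of the boundary, and one looks for an evolution $t\to(u(t),\Gamma(t))$ such that:
\begin{itemize}
\item[(1)] the crack never heals;
\item[(2)] at each time the energy is minimal among the configurations with a larger crack;
\item[(3)] the increment of the energy equals the work of the boundary loading.
\end{itemize}

The first existence results, by Dal Maso and Toader \cite{DT} for antiplanar shear and by Chambolle \cite{Ch1} for plane elasticity, concern planar cracks with a bounded number of components. Francfort and Larsen \cite{FL} treated arbitrary cracks in the antiplanar case by means of their jump transfer lemma. Dal Maso, Francfort and Toader \cite{DFT} extended this method to energies which control the full gradient. For linearized elasticity, Friedrich and Solombrino \cite{FS} proved existence in dimension two, in the space $GSBD$ of Dal Maso \cite{DM}. Their proof rests on the planar piecewise Korn inequality of \cite{Fr}, and they left higher dimensions open. To our knowledge the three-dimensional problem has remained open since.

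In computations (see \cite{BFM}), the energy \eqref{griffith} is replaced by the functional of Ambrosio-Tortorelli type \cite{AT}
$$
F_\eps(u,v)=\int_\Om(\eta_\eps+v^2)\,\C e(u):e(u)\,dx+\frac\eps2\int_\Om|\nabla v|^2\,dx+\frac1{2\eps}\int_\Om(1-v)^2\,dx,
$$
with $0<\eta_\eps\ll\eps$, and the phase field $v$ is required to decrease in time. For the static problem this is justified by the $\Gamma$-convergence results of \cite{Ch2,Iu,CC1}. For the evolution, Giacomini \cite{Gi} proved convergence in the antiplanar case, where $u$ is scalar. He assumes that $g$ is bounded, and replaces it by continuous data along a suitable diagonal sequence. The bulk and surface energies then converge outside a countable set of times. Other approximations of the evolution have been obtained more recently, in dimension two in \cite{CFS,FSS} and for scalar displacements in \cite{DF}.

The aim of this paper is to prove the convergence for the full system of linearized elasticity, in every dimension $N\ge2$. We only assume $g\in W^{1,1}([0,1];H^1(\Om;\R^N))$, and $\C$ may be anisotropic and heterogeneous. Let $(u_n,v_n)$ be quasi-static evolutions for $F_{\eps_n}$, either continuous in time or discrete with any vanishing time step. We show that, along a subsequence and for \emph{every} $t$,
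$$
v_n(t)\,e(u_n(t))\to e(u(t))\ \text{ in }L^2,\qquad
\Big(\frac{\eps_n}2|\nabla v_n(t)|^2+\frac{(1-v_n(t))^2}{2\eps_n}\Big)dx\stackrel{*}{\weak}\hn\res\Gamma(t),
$$
where $(u,\Gamma)$ satisfies (1), (2), (3). The existence of such an evolution is part of the conclusion.

The main step is the stability of (2). To transfer the jump of a competitor onto the approximating cracks, as in \cite{FL,Gi}, one must know that these cracks almost disconnect a small ball around a jump point of the limit. In the scalar case this follows from the coarea formula, which is of no use when only $e(u)$ is controlled. We replace it by a piecewise Korn-Poincar\'e inequality valid in any dimension (Theorem \ref{korn}). It states that a displacement with small strain and a jump set of bounded area is close in measure to a piecewise rigid one, whose interfaces lie in the jump set up to an arbitrarily small area. For $N=2$ an inequality of this kind, which also controls the gradient, is proved in \cite{FS}.

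Our proof of this inequality uses no topological information on the crack. As in \cite{CCI,CC1,CCS}, we attach a rigid motion to each cube which contains little jump. Two different rigid motions can be close only near a set of codimension two (see also \cite{FS2}), which we think of as a hinge. We remove thin neighborhoods of all possible hinges, at all scales. Then we introduce a metric in which a short path crosses $O(k^2)$ relevant cubes of side $2^{-k}$, and we take balls of this metric as the pieces of the partition. The key point is that the rigid motions at the two ends of a short path are close. Splitting the path repeatedly at a weighted median, we show that an error made at scale $2^{-k}$ is amplified at most by $\exp(C\log^2k)$, while its size is exponentially small in $k$.

A second difficulty is to turn a separating set into an admissible phase field lying below $v_n(t)$. We do this by a Lipschitz truncation of a signed copy of $v_n(t)$. The passage to the limit in time then follows the scheme of \cite{FL,Gi}.

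Section \ref{notation} collects the notation and the known results that we use, and Section \ref{main} contains the statements. Section \ref{atevol} deals with the evolutions for $F_\eps$. In Section \ref{growth} we prove the convergence theorem. The jump transfer and the Korn-Poincar\'e inequality on which it relies are proved in Sections \ref{sectransfer} and \ref{seckorn}.

\section{Notation and Preliminaries}\label{notation}

{\it Basic notation.} Throughout the paper:
\begin{itemize}
\item[-] $\Om\subseteq\R^N$, $N\ge2$, is bounded, open and connected, with Lipschitz boundary;
\item[-] $\dD\subseteq\partial\Om$ is nonempty and relatively open, $\dN:=\partial\Om\setminus\dD$, and
\begin{equation}\label{bdry}
\hn(\overline{\dD}\setminus\dD)=0;
\end{equation}
\item[-] $B$ is an open ball containing $\Omb$, and $\Om':=B\setminus\dN$; boundary data are extended to $H^1(B;\R^N)$ by a fixed bounded linear operator;
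\item[-] $\C$ is a bounded measurable field of symmetric, uniformly positive definite operators on symmetric matrices; we write $\langle\xi,\zeta\rangle:=\int_\Om\C\xi:\zeta\,dx$ and $\|\xi\|^2:=\langle\xi,\xi\rangle$;
\item[-] $\partial^*E$ is the essential boundary of $E$ in $\R^N$, and $\tsub$ is inclusion up to an $\hn$-null set;
\item[-] a rectifiable set is a countably $\hn$-rectifiable Borel set;
\item[-] Sobolev functions are identified with their precise representatives;
\item[-] a rigid motion is an affine map with skew-symmetric gradient.
\end{itemize}
The letter $c$ denotes constants which may change from line to line. If $a$ is affine and $G\subseteq B_r(x)$ satisfies $|G|\ge\beta r^N$, then
\begin{equation}\label{affine}
\|a\|_{L^\infty(B_r(x))}\le c(N,p,\beta)\,r^{-N/p}\|a\|_{L^p(G)}.
\end{equation}

\vskip10pt
{\it Generalized special functions of bounded deformation.} We refer to \cite{AFP} for $BV$ functions and to \cite{DM} for $GSBD$. For $U$ open and $1<p<\infty$, $GSBD^p(U)$ is the vector space of all $u\in GSBD(U)$ with $e(u)\in L^p$ and $\hn(J_u)<\infty$. The jump set $J_u$ is rectifiable, and $u$ has one-sided approximate limits at $\hn$-a.e.\ point of any rectifiable set. If $E$ has finite perimeter, then $u1_E\in GSBD^p(U)$, $e(u1_E)=e(u)1_E$ and $J_{u1_E}\tsub J_u\cup\partial^*E$.

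The following compactness theorem is \cite[Theorem 1.1]{CC2}.

\begin{theorem}\label{compact}
Let $U$ be a ball and let $u_k\in GSBD^2(U)$ satisfy $\|e(u_k)\|_{L^2}+\hn(J_{u_k})\le C$. Up to a subsequence, $A:=\{|u_k|\to\infty\}$ has finite perimeter, and there is $u\in GSBD^2(U)$, with $u=0$ on $A$, such that $u_k\to u$ a.e.\ in $U\setminus A$, $e(u_k)\weak e(u)$ in $L^2(U\setminus A)$, and
$$
\hn\big(U\cap(J_u\cup\partial^*A)\big)\le\liminf_k\hn(J_{u_k}).
$$
\end{theorem}

Applying the last inequality in every smaller ball, we see that for a Borel set $K$ with $\hn(K)<\infty$
\begin{equation}\label{closure}
J_{u_k}\tsub K\ \text{ for all }k\quad\Longrightarrow\quad U\cap(J_u\cup\partial^*A)\tsub K.
\end{equation}
The next density result is \cite[Theorem 1.1]{CC1}.

\begin{theorem}\label{density}
Let $U$ be a ball and $u\in GSBD^p(U)$. There are $u_k\in SBV^p(U;\R^N)\cap L^\infty$ such that $J_{u_k}$ is closed in $U$ and contained in a finite union of closed pieces of $C^1$ hypersurfaces, $u_k\in W^{1,\infty}(U\setminus J_{u_k};\R^N)$, and
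$$
u_k\to u\ \text{in measure},\qquad e(u_k)\to e(u)\ \text{in }L^p,\qquad\hn(J_{u_k}\triangle J_u)\to0.
$$
If $u\in L^p$, then also $u_k\to u$ in $L^p$.
\end{theorem}

We also need two results on functions with a small jump set. The first is from \cite{CCF}, in the form recalled in \cite[Section 2]{CC2}. The second is \cite[Theorem 4.1]{CCS}.

\begin{theorem}\label{small}
Let $1<p<\infty$.
\begin{itemize}
\item[(a)] If $Q$ is an open cube of side $r$ and $u\in GSBD^p(Q)$, there are a rigid motion $a$ and a set $\omega\subseteq Q$ such that, with $c=c(N,p)$,
$$
|\omega|\le cr\,\hn(J_u),\qquad\int_{Q\setminus\omega}|u-a|^p\,dx\le cr^p\int_Q|e(u)|^p\,dx.
$$
\item[(b)] If $U$ is a bounded connected Lipschitz open set and $u\in GSBD^p(U)$, there are $y\in W^{1,p}(U;\R^N)$ and $\omega\subseteq U$ such that $u=y$ in $U\setminus\omega$ and, with $c=c(U,p)$,
$$
\hn(\partial^*\omega)\le c\,\hn(J_u),\qquad\int_U|e(y)|^p\,dx\le c\int_U|e(u)|^p\,dx.
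$$
\end{itemize}
\end{theorem}

\vskip10pt
{\it Quasi-static evolution of brittle fractures.} For $g\in H^1(\Om;\R^N)$ we set
$$
AD(g):=\{u\in GSBD^2(B):\ u=g\text{ a.e.\ in }B\setminus\Om\},\qquad S(u):=J_u\cap\Om'.
$$
Thus $S(u)$ consists of the jumps of $u$ in $\Om$ and of the points of $\dD$ where the boundary condition fails. The following is the notion of evolution used in \cite{FL,FS}.

\begin{definition}\label{qse}
Let $g\in W^{1,1}([0,1];H^1(\Om;\R^N))$. A \emph{quasi-static evolution} with datum $g$ is a map $t\to(u(t),\Gamma(t))$, where $u(t)\in AD(g(t))$, $\Gamma(t)\subseteq\Om\cup\dD$ is rectifiable with finite $\hn$-measure, and $S(u(t))\tsub\Gamma(t)$, such that:
\begin{itemize}
\item[(a)] $\Gamma(s)\subseteq\Gamma(t)$ for $s\le t$;
\item[(b)] $\Gamma(0)=S(u(0))$, and $u(0)$ minimizes $\|e(z)\|^2+\hn(S(z))$ in $AD(g(0))$;
\item[(c)] $\|e(u(t))\|^2\le\|e(z)\|^2+\hn(S(z)\setminus\Gamma(t))$ for all $t$ and all $z\in AD(g(t))$;
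\item[(d)] the energy $\Es(t):=\|e(u(t))\|^2+\hn(\Gamma(t))$ satisfies
$$
\Es(t)=\Es(0)+2\int_0^t\langle e(u(\tau)),e(\dot g(\tau))\rangle\,d\tau.
$$
\end{itemize}
\end{definition}

\vskip10pt
{\it The Ambrosio-Tortorelli functional.} We fix $\eps_n,\eta_n\in\,]0,1]$ with $\eps_n\to0$ and $\eta_n/\eps_n\to0$. Let
$$
\Us(g):=\{u\in H^1(\Om;\R^N):u=g\text{ on }\dD\},\quad
\Vs:=\{v\in H^1(\Om;[0,1]):v=1\text{ on }\dD\}.
$$
We extend $u\in\Us(g)$ by $g$ and $v\in\Vs$ by $1$ outside $\Om$, so that they belong to $H^1(\Om')$. We set
$$
\mu_n[v]:=\Big(\frac{\eps_n}2|\nabla v|^2+\frac{(1-v)^2}{2\eps_n}\Big)dx\res\Om,\qquad MM_n(v):=\mu_n[v](\Om),
$$
$$
\alpha_n[v]:=\sqrt{\eta_n+v^2},\qquad F_n(u,v):=\|\alpha_n[v]e(u)\|^2+MM_n(v).
$$
If $MM_n(v_n)$ is bounded, then $v_n\to1$ in $L^2$. Moreover
\begin{equation}\label{mm}
(1-v)|\nabla v|\,dx\le\mu_n[v],\qquad MM_n(v\wedge w)+MM_n(v\vee w)=MM_n(v)+MM_n(w).
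\end{equation}
For $0<\sigma<1$, the function $T_\sigma v:=(v-\sigma)^+/(1-\sigma)$ belongs to $\Vs$, and
\begin{equation}\label{trunc}
T_\sigma v\le v,\qquad MM_n(T_\sigma v)\le(1-\sigma)^{-2}MM_n(v).
\end{equation}

\section{The Main Results}\label{main}

From now on $g\in W^{1,1}([0,1];H^1(\Om;\R^N))$. The following definition covers both the time-continuous evolutions of \cite{Gi} and the time-discrete ones (see Proposition \ref{examples}).

\begin{definition}\label{approx}
A sequence of measurable maps $t\to(u_n(t),v_n(t))\in\Us(g_n(t))\times\Vs$ is an \emph{approximating evolution} with datum $g$ if $\sup_t\|g_n(t)-g(t)\|_{H^1}\to0$ and:
\begin{itemize}
\item[(a)] $v_n(t)\le v_n(s)$ for $s\le t$;
\item[(b)] $(u_n(0),v_n(0))$ minimizes $F_n$ in $\Us(g_n(0))\times\Vs$;
\item[(c)] $F_n(u_n(t),v_n(t))\le F_n(z,w)$ for all $t$ and all $(z,w)\in\Us(g_n(t))\times\Vs$ with $w\le v_n(t)$;
\item[(d)] there are numbers $o_n\to0$ such that for all $t$
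$$
F_n(u_n(t),v_n(t))\le F_n(u_n(0),v_n(0))+2\int_0^t\big\langle(\eta_n+v_n^2(\tau))e(u_n(\tau)),e(\dot g(\tau))\big\rangle\,d\tau+o_n.
$$
\end{itemize}
\end{definition}

We say that a set of finite perimeter $P\subseteq\Om$ is \emph{detached} by a crack $\Gamma$ if $\partial^*P\tsub\Gamma\cup\dN$. On such a set the energy determines the displacement only up to a rigid motion.

\begin{theorem}\label{mainthm}
Let $N\ge2$ and let $(u_n,v_n)$ be an approximating evolution with datum $g$. There exist a subsequence, independent of $t$, and a quasi-static evolution $(u,\Gamma)$ with datum $g$ such that for every $t\in[0,1]$:
\begin{itemize}
\item[(a)] $F_n(u_n(t),v_n(t))\to\Es(t)$;
\item[(b)] $\alpha_n[v_n(t)]e(u_n(t))$ and $v_n(t)e(u_n(t))$ converge to $e(u(t))$ strongly in $L^2(\Om)$;
\item[(c)] $MM_n(v_n(t))\to\hn(\Gamma(t))$, and $\mu_n[v_n(t)]\stackrel{*}{\weak}\hn\res\Gamma(t)$ as measures on $\R^N$;
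\item[(d)] $u_n(t)\to u(t)$ in measure on every measurable set $G\subseteq\Om$ such that $|G\cap P|=0$ for all $P$ detached by $\Gamma(t)$.
\end{itemize}
Moreover $\Gamma(t)=\bigcup_{s\in D,\,s\le t}S(u(s))$ for a countable dense set $D\subseteq[0,1]$.
\end{theorem}

Since approximating evolutions exist, we obtain the following consequence.

\begin{corollary}
In every dimension $N\ge2$ and for every $g\in W^{1,1}([0,1];H^1(\Om;\R^N))$, there exists a quasi-static evolution with datum $g$.
\end{corollary}

The proof of Theorem \ref{mainthm} depends on the following inequality. Here $B_r:=B_r(0)$.

\begin{theorem}\label{korn}
Let $N\ge2$, $1<p<\infty$ and $M,\delta>0$. There is $C=C(N,p,M,\delta)$ with the following property. If $u\in GSBD^p(B_2)$, $\hn(J_u)\le M$ and $\|e(u)\|_{L^p(B_2)}<\kappa$, then there are a partition of $B_1$ into at most $C$ sets of finite perimeter $P_j$, and rigid motions $a_j$, such that
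\begin{equation}\label{kornineq}
\hn\Big(\Big(B_1\cap\bigcup_j\partial^*P_j\Big)\setminus J_u\Big)\le\delta,\qquad
\sum_j\big|\{x\in P_j:|u(x)-a_j(x)|>C\kappa\}\big|\le\delta.
\end{equation}
\end{theorem}

Theorem \ref{mainthm} is proved in Section \ref{growth}. The proof of Theorem \ref{korn}, in Section \ref{seckorn}, uses only Section \ref{notation}.

\section{Quasi-static evolution for the Ambrosio-Tortorelli functional}\label{atevol}

In this section we adapt the constructions and estimates of \cite[Sections 4 and 5]{Gi} to elasticity.

Fix $n$ and a partition $0=t_0<\dots<t_m=1$. Let $(u^0,v^0)$ minimize $F_n$ in $\Us(g(0))\times\Vs$, and let $(u^{i+1},v^{i+1})$ minimize $F_n$ in $\Us(g(t_{i+1}))\times\Vs$ under the constraint $v\le v^i$. Minimizers exist by Korn's inequality and the direct method. The \emph{discrete evolution} is the map equal to $(u^i,v^i)$ on $[t_i,t_{i+1}[$ and to $(u^m,v^m)$ at $t=1$.

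A \emph{continuous evolution} for $F_n$ with datum $g$ is a measurable map which satisfies (a)--(d) of Definition \ref{approx} with $g_n=g$, $o_n=0$ and equality in (d).

\begin{proposition}\label{examples}
Continuous evolutions exist for every $n$ and $g$. Each of the following is an approximating evolution with datum $g$:
\begin{itemize}
\item[(a)] any sequence of discrete evolutions for $F_n$ on partitions whose mesh tends to $0$;
\item[(b)] any sequence of continuous evolutions for $F_n$ with data $g_n\to g$ in $W^{1,1}([0,1];H^1)$, for instance $g_n=g$.
\end{itemize}
\end{proposition}

\begin{proof}
Comparison with $(g_n(t),v_n(t))$ shows that Definition \ref{approx}(c) implies
\begin{equation}\label{bulkbound}
\|\alpha_n[v_n(t)]e(u_n(t))\|\le\sqrt2\,\|e(g_n(t))\|.
\end{equation}
This gives (b), because replacing $\dot g_n$ by $\dot g$ in the energy balance produces a vanishing error.

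In case (a), let $g_n(t):=g(t_i)$ on $[t_i,t_{i+1}[$ and $g_n(1):=g(1)$. Only the energy inequality needs a proof. Comparing with $(u^i+g(t_{i+1})-g(t_i),v^i)$ we get
$$
F_n(u^{i+1},v^{i+1})\le F_n(u^i,v^i)+2\int_{t_i}^{t_{i+1}}\big\langle(\eta_n+(v^i)^2)e(u^i),e(\dot g)\big\rangle\,d\tau+2\Big(\int_{t_i}^{t_{i+1}}\|e(\dot g)\|\,d\tau\Big)^2.
$$
Summing, and using \eqref{bulkbound} on the last incomplete interval, we obtain Definition \ref{approx}(d) with $o_n\le c\max_i\int_{t_i}^{t_{i+1}}\|e(\dot g)\|\,d\tau$.

Finally fix $n$, and take discrete evolutions $(u_k,v_k)$ with piecewise constant data $g_k$ and mesh tending to $0$. They are bounded in $H^1$. By monotonicity and Helly's theorem, along a subsequence $v_k(t)\weak v(t)$ in $H^1$ for all $t$. The coefficients $\eta_n+v_k^2(t)$ converge in measure and are bounded away from $0$. Hence $u_k(t)$ converges strongly in $H^1$ to the minimizer $u(t)$ of $F_n(\cdot,v(t))$ in $\Us(g(t))$. Given $(z,w)$ with $w\le v(t)$, we compare $(u_k(t),v_k(t))$ with $(z+g_k(t)-g(t),w\wedge v_k(t))$. By \eqref{mm}, and since $w\vee v_k(t)\weak v(t)$,
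$$
\limsup_k\big[MM_n(w\wedge v_k(t))-MM_n(v_k(t))\big]\le MM_n(w)-MM_n(v(t)).
$$
So minimality passes to the limit. The initial minimality and the energy inequality follow by lower semicontinuity. The map $t\to(u(t),v(t))$ is continuous in $H^1\times L^2$ outside a countable set. Therefore the opposite energy inequality follows by testing the minimality at time $s<t$ with $(u(t)-g(t)+g(s),v(t))$ and taking Riemann sums, as in Step 4 of the proof of Theorem \ref{mainthm}.
\end{proof}

For an approximating evolution we write
$$
\xi_n(t):=\alpha_n[v_n(t)]e(u_n(t)),\qquad\lambda_n(t):=MM_n(v_n(t)).
$$

\begin{lemma}\label{estimates}
The quantities $\|\xi_n(t)\|$ and $\lambda_n(t)$ are bounded uniformly in $n$ and $t$, and each $\lambda_n$ is nondecreasing. Moreover, for $s\le t$,
\begin{equation}\label{twotimes}
\Big\|\xi_n(t)-\frac{\alpha_n[v_n(t)]}{\alpha_n[v_n(s)]}\xi_n(s)\Big\|^2\le2(\lambda_n(t)-\lambda_n(s))+c\,\|e(g_n(t)-g_n(s))\|.
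\end{equation}
\end{lemma}

\begin{proof}
The bounds follow from \eqref{bulkbound}, from $F_n(u_n(0),v_n(0))\le F_n(g_n(0),1)$, and from the energy inequality. Testing the minimality at time $s$ with $(u_n(s),v_n(t))$ gives $\lambda_n(s)\le\lambda_n(t)$.

Let $h:=g_n(t)-g_n(s)$ and $\alpha:=\alpha_n[v_n(t)]$. Since $u_n(t)$ minimizes $\|\alpha e(\cdot)\|^2$ in $\Us(g_n(t))$,
$$
\|\alpha e(u_n(s)+h)-\xi_n(t)\|^2=\|\alpha e(u_n(s)+h)\|^2-\|\xi_n(t)\|^2\le\|\xi_n(s)\|^2-\|\xi_n(t)\|^2+c\|e(h)\|.
$$
Testing the minimality at time $s$ with $(u_n(t)-h,v_n(t))$ gives
$$
\|\xi_n(s)\|^2-\|\xi_n(t)\|^2\le\lambda_n(t)-\lambda_n(s)+c\|e(h)\|.
$$
These two inequalities imply \eqref{twotimes}.
\end{proof}

\section{Quasi-static growth of brittle fracture}\label{growth}

We first define what it means for a sequence of phase fields to contain a crack. Given $x\in\R^N$, a unit vector $\nu$, $r>0$ and $0<\sigma<1/4$, let
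$$
h(y):=\frac{(y-x)\cdot\nu}{r},\qquad V^\pm:=B_r(x)\cap\{\pm h>\sigma\}.
$$

\begin{definition}\label{cut}
A sequence $(v_n)$ in $\Vs$ \emph{separates at $x\in\Om'$ in the direction $\nu$} if for every $\sigma\in\,]0,1/4[$ there is $r_0>0$ with the following property. For every $r<r_0$, and all $n$ large enough depending on $\sigma$ and $r$, there is a set $E_n$ of finite perimeter such that
\begin{equation}\label{sep}
V^+\subseteq E_n\subseteq B_r(x)\setminus V^-,\qquad\int_{B_r(x)\cap\partial^*E_n}(v_n-\sigma)^+\,d\hn\le\sigma r^{N-1}.
\end{equation}
A rectifiable set $\Gamma\subseteq\Om'$ is \emph{cut by $(v_n)$} if $(v_n)$ separates at $\hn$-a.e.\ $x\in\Gamma$ in the direction normal to $\Gamma$.
\end{definition}

Passing to complements shows that the sign of $\nu$ is irrelevant. Borel subsets and countable unions of sets cut by $(v_n)$ are cut by $(v_n)$. The property is also preserved when we pass to a subsequence or to smaller phase fields.

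\begin{proposition}\label{limitcut}
Let $f_n\to f$ in $H^1(\Om;\R^N)$, and let $(u_n,v_n)\in\Us(f_n)\times\Vs$ satisfy $F_n(u_n,v_n)\le C$. Up to a subsequence, there are a set of finite perimeter $A\subseteq\Om$ and $u\in AD(f)$, with $u=0$ on $A$, such that:
\begin{itemize}
\item[(a)] $u_n\to u$ in measure in $B\setminus A$, and $|u_n|\to\infty$ in measure in $A$;
\item[(b)] $\alpha_n[v_n]e(u_n)\weak e(u)$ in $L^2(\Om\setminus A)$;
\item[(c)] $\Om'\cap(J_u\cup\partial^*A)$ is cut by $(v_n)$.
\end{itemize}
\end{proposition}

\begin{proof}
By \eqref{mm} and the coarea formula, there are $b_n\in\,]1/4,1/2[$ such that the sets $\{v_n>b_n\}$ have bounded perimeters. We apply Theorem \ref{compact} in $B$ to $u_n1_{\{v_n>b_n\}}$. Since $|\{v_n\le b_n\}|\to0$ and $\alpha_n[v_n]\to1$ in measure, (a) and (b) follow.

To prove (c), we may assume that the measures $m_n:=v_n^2|e(u_n)|^2dx\res\Om'+\mu_n[v_n]$ converge weakly$^*$ to a finite measure $m$. Set $\bar u:=u$ outside $A$ and $\bar u:=\infty$ on $A$, with values in the one-point compactification of $\R^N$. For $\hn$-a.e.\ $x\in\Om'\cap(J_u\cup\partial^*A)$ the following two facts hold.
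\begin{itemize}
\item[-] $\limsup_{r\to0}r^{1-N}m(\overline B_{2r}(x))<\infty$, by \cite[Theorem 2.56]{AFP}.
\item[-] For a suitable orientation $\nu$ of the normal, $\bar u(x+r\,\cdot)$ converges in measure on $B_1^\pm:=B_1\cap\{\pm y\cdot\nu>0\}$ to constants $u^\pm$, with $u^-\in\R^N$ and $u^+\neq u^-$ (possibly $u^+=\infty$).
\end{itemize}
Fix such a point, and suppose that $(v_n)$ does not separate there. Then there are $\sigma$ and $r_j\to0$ such that, for each $j$, no set satisfies \eqref{sep} with $r=r_j$ for infinitely many $n$. Among these indices we choose $n_j\to\infty$ so large that $m_{n_j}(B_{2r_j}(x))\le cr_j^{N-1}$ and $u_{n_j}(x+r_j\,\cdot)\to u^\pm$, $v_{n_j}(x+r_j\,\cdot)\to1$ in measure on $B_1^\pm$. By the coarea formula there is $b_j\in\,]\sigma/2,\sigma[$ such that
$$
U_j(y):=\big(u_{n_j}1_{\{v_{n_j}>b_j\}}\big)(x+r_jy)
$$
satisfies
$$
\hn(J_{U_j}\cap B_2)\le c/\sigma,\qquad\int_{B_2}|e(U_j)|^2\,dy\le cr_j/\sigma^2.
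$$
Note that $U_j\to u^\pm$ in measure on $B_1^\pm$. Note also that $v_{n_j}(x+r_jy)=b_j<\sigma$ for $\hn$-a.e.\ $y\in J_{U_j}\cap B_2$.

We apply Theorem \ref{korn} to $U_j$, with $p=2$, $\delta:=\sigma^2/5$ and suitable $\kappa_j\to0$. We get partitions $(P^j_i)_i$ with a fixed number of possibly empty pieces, and rigid motions $a_i^j$. They satisfy $|U_j-a_i^j|\le C\kappa_j$ on $P_i^j\setminus X_j$, where $|X_j|\le\delta$. We may assume that $\beta_i:=\lim_j|(P_i^j\cap B_1^-)\setminus X_j|$ exists for each $i$. If $\beta_i>0$, then $a_i^j\to u^-$ uniformly on $B_1$ by \eqref{affine}, and therefore $|(P_i^j\cap B_1^+)\setminus X_j|\to0$. Hence $G_j:=\bigcup_{\beta_i=0}P_i^j$ satisfies, for $j$ large,
$$
|G_j\triangle B_1^+|\le2\delta,\qquad\hn\big((B_1\cap\partial^*G_j)\setminus J_{U_j}\big)\le\delta.
$$
By Fubini's theorem there are $s^+\in\,]0,\sigma[$ and $s^-\in\,]-\sigma,0[$ such that $G_j$ has density $1$ on $B_1\cap\{y\cdot\nu=s^+\}$ and density $0$ on $B_1\cap\{y\cdot\nu=s^-\}$, in each case outside a set of $\hn$-measure at most $2\delta/\sigma$. The set
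$$
E:=B_1\cap\big(G_j\cup\{y\cdot\nu>s^+\}\big)\cap\{y\cdot\nu>s^-\}
$$
then satisfies $\hn((B_1\cap\partial^*E)\setminus J_{U_j})\le\delta+4\delta/\sigma\le\sigma$. So $x+r_jE$ satisfies \eqref{sep} for $n=n_j$, which is a contradiction.
\end{proof}

\begin{proposition}\label{lower}
Let $\Gamma$ be cut by $(v_n)$, and let $\mu_n[v_n]\stackrel{*}{\weak}\mu$. Then $\hn\res\Gamma\le\mu$.
\end{proposition}

\begin{proof}
Suppose that $(v_n)$ separates at $x$, and let $\sigma,r,E_n$ be as in \eqref{sep}. Put $\Phi(s):=\int_\sigma^{s\vee\sigma}(1-\tau)\,d\tau$, so that $\Phi(s)\le(s-\sigma)^+$, and let $\phi_n:=(2\cdot1_{E_n}-1)\Phi(v_n)$. By \eqref{mm} and \eqref{sep},
$$
|D\phi_n|(B_r(x))\le\mu_n[v_n](B_r(x))+2\sigma r^{N-1}.
$$
Every $L^1$ limit point of $(\phi_n)$ equals $\pm(1-\sigma)^2/2$ on $V^\pm$. By lower semicontinuity and slicing in the direction $\nu$,
$$
(1-\sigma)^2(1-\sigma^2)^{\frac{N-1}2}\omega_{N-1}r^{N-1}\le\mu(\overline B_r(x))+2\sigma r^{N-1},
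$$
where $\omega_{N-1}$ is the measure of the unit ball of $\R^{N-1}$. We let $r\to0$ and then $\sigma\to0$. Thus the $(N-1)$-dimensional lower density of $\mu$ at $x$ is at least $1$, and \cite[Theorem 2.56]{AFP} gives the conclusion.
\end{proof}

The following jump transfer theorem is proved in Section \ref{sectransfer}.

\begin{theorem}\label{transfer}
Let $v_n\in\Vs$ satisfy $MM_n(v_n)\le C$, and let $\Gamma$ be cut by $(v_n)$. For every $z\in AD(0)$ there are $z_n\in\Us(0)$ and $w_n\in\Vs$, with $w_n\le v_n$, such that
$$
\alpha_n[w_n]e(z_n)\to e(z)\ \text{ in }L^2(\Om),\qquad\limsup_n\big[MM_n(w_n)-MM_n(v_n)\big]\le\hn(S(z)\setminus\Gamma).
$$
\end{theorem}

\begin{proof}[Proof of Theorem \ref{mainthm}]
{\it Step 1: the crack.} By Lemma \ref{estimates} and Helly's theorem, we may assume that $\lambda_n\to\lambda$ pointwise, with $\lambda$ nondecreasing. Let $D\subseteq[0,1]$ be countable and dense, and let it contain $0$ and all discontinuity points of $\lambda$. By a diagonal argument, Proposition \ref{limitcut} holds along a single subsequence for all $t\in D$. Call $u(t)$ and $A(t)$ the limits. For $t\in[0,1]$ set
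$$
\Gamma(t):=\bigcup_{s\in D,\ s\le t}S(u(s)),
$$
where we discard from each $S(u(s))$ the $\hn$-null part outside $\Omb$. Since $v_n(t)\le v_n(s)$ for $s\le t$, the set $\Gamma(t)$ is cut by $(v_n(t))$. By Proposition \ref{lower},
\begin{equation}\label{lambdalower}
\hn(\Gamma(t))\le\lambda(t).
\end{equation}
Let $t\in[0,1]$ and $z\in AD(g(t))$. We apply Theorem \ref{transfer} to $z-g(t)$, and test the minimality of $(u_n(t),v_n(t))$ with $(z_n+g_n(t),w_n)$. Since $w_n\to1$ in measure, we obtain
\begin{equation}\label{key}
\limsup_n\|\xi_n(t)\|^2\le\|e(z)\|^2+\hn(S(z)\setminus\Gamma(t)).
\end{equation}

{\it Step 2: convergence of the strains.} Let $t\in D$. Since $e(u(t))=0$ on $A(t)$, Proposition \ref{limitcut}(b) gives $\langle\xi_n(t),e(u(t))\rangle\to\|e(u(t))\|^2$. Together with \eqref{key} for $z=u(t)$, this shows that
\begin{equation}\label{strong}
\xi_n(t)\to e(u(t))\quad\text{strongly in }L^2(\Om).
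\end{equation}
The quotient in \eqref{twotimes} is at most $1$ and tends to $1$ in measure. Hence, whenever \eqref{strong} holds at a time $s\le t$,
\begin{equation}\label{modulus}
\limsup_n\|\xi_n(t)-e(u(s))\|^2\le2(\lambda(t)-\lambda(s))+c\,\|e(g(t)-g(s))\|.
\end{equation}
Now let $t\notin D$, and choose $s_k\in D$ with $s_k\nearrow t$. As $\lambda$ is continuous at $t$, \eqref{modulus} shows that $(\xi_n(t))_n$ is a Cauchy sequence. Its limit $\xi$ is also the strong limit of $e(u(s_k))$. We apply Theorem \ref{compact} and \eqref{closure} to $u(s_k)$, with $K=\Gamma(t)\cup\dN$. We obtain $u(t)\in AD(g(t))$ with $S(u(t))\tsub\Gamma(t)$ and $e(u(t))=\xi1_{\Om\setminus A}$ in $\Om$, for some set $A$. By \eqref{key} with $z=u(t)$ we have $\|\xi\|\le\|e(u(t))\|$, so $\xi=e(u(t))$.

Thus \eqref{strong} holds for every $t$. This proves (b), because $v_n/\alpha_n[v_n]$ is at most $1$ and tends to $1$ in measure. By \eqref{modulus}, the bounded map $t\to e(u(t))\in L^2(\Om)$ is continuous outside $D$. Inequality \eqref{key} now gives Definition \ref{qse}(c).

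{\it Step 3: the initial time.} Let $z\in AD(g(0))$. We apply Theorem \ref{transfer} to $z-g(0)$, with $v_n\equiv1$ and $\Gamma=\emptyset$, and use Definition \ref{approx}(b). This gives
$$
\|e(u(0))\|^2+\lambda(0)\le\|e(z)\|^2+\hn(S(z)).
$$
By \eqref{lambdalower} we get Definition \ref{qse}(b). Choosing $z=u(0)$, we also get $\lambda(0)=\hn(\Gamma(0))$.

{\it Step 4: the energy balance.} By \eqref{strong} and dominated convergence, Definition \ref{approx}(d) yields
\begin{equation}\label{upper}
\Es(t)\le\|e(u(t))\|^2+\lambda(t)\le\Es(0)+2\int_0^t\langle e(u(\tau)),e(\dot g(\tau))\rangle\,d\tau.
\end{equation}
For $s<s'$ we test the minimality of $u(s)$ with $u(s')-g(s')+g(s)$, and find
$$
\Es(s')-\Es(s)\ge2\int_s^{s'}\langle e(u(s')),e(\dot g(\tau))\rangle\,d\tau-\Big(\int_s^{s'}\|e(\dot g(\tau))\|\,d\tau\Big)^2.
$$
We sum over a partition of $[0,t]$ and let the mesh tend to $0$. Since $e(u(\cdot))$ is bounded and continuous a.e., $\Es(t)$ is at least the right-hand side of \eqref{upper}. So both inequalities in \eqref{upper} are equalities. Hence $(u,\Gamma)$ is a quasi-static evolution, $\lambda(t)=\hn(\Gamma(t))$, and (a) holds. Every weak$^*$ limit point of $\mu_n[v_n(t)]$ has mass $\lambda(t)$, and it dominates $\hn\res\Gamma(t)$ by Proposition \ref{lower}. This proves (c).

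{\it Step 5: the displacements.} Fix $t$. Any subsequence has a further subsequence along which Proposition \ref{limitcut} holds for $(u_n(t),v_n(t))$, with limits $\tilde u$ and $A$. By Proposition \ref{lower} and (c), $J_{\tilde u}\cup\partial^*A\tsub\Gamma(t)\cup\dN$. In particular $A$ is detached by $\Gamma(t)$. The function $y:=(\tilde u-u(t))1_{B\setminus A}$ belongs to $AD(0)$, and it satisfies $e(y)=0$ and $J_y\tsub\Gamma(t)\cup\dN$. Theorem \ref{compact} and \eqref{closure}, applied to the sequence $(ky)_k$, show that $\{y\ne0\}$ is detached too. Outside these two sets $u_n(t)\to u(t)$ in measure, and (d) follows.
\end{proof}

\section{Proof of Theorem \ref{transfer}}\label{sectransfer}

We begin with the case $v_n\equiv1$, $\Gamma=\emptyset$. This is the static $\Gamma$-limsup inequality, proved in \cite{CC1} under a star-shapedness condition on $\dD$. We include a proof which uses only \eqref{bdry}.

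\begin{lemma}\label{static}
For every $z\in AD(0)$ there are $z_n\in\Us(0)$ and $w_n\in\Vs$ such that $\alpha_n[w_n]e(z_n)\to e(z)$ in $L^2(\Om)$ and $\limsup_nMM_n(w_n)\le\hn(S(z))$.
\end{lemma}

\begin{proof}
By a diagonal argument, it suffices to obtain both conclusions up to arbitrarily small errors.

{\it Step 1.} Let $z_k$ approximate $z$ in $B$ as in Theorem \ref{density}. We apply Theorem \ref{small}(b) to $z_k$ in each of the finitely many components of $B\setminus\Omb$. We get $y_k\in H^1(B\setminus\Omb;\R^N)$ and $\omega_k\subseteq B\setminus\Omb$ such that $z_k=y_k$ outside $\omega_k$, $\hn(\partial^*\omega_k)\to0$ and $e(y_k)\to0$ in $L^2$. Since $y_k\to0$ in measure, Korn's inequality gives $y_k\to0$ in $H^1$. We extend $y_k$ to $B$ in such a way that this convergence is preserved. The functions
$$
(z_k-y_k)1_\Om=(z_k-y_k)1_{B\setminus\omega_k}
$$
belong to $AD(0)$, their strains converge to $e(z)$, and their jump sets lie in $J_{z_k}\cup\partial^*\omega_k$. So we may assume that $z\in SBV^2(B;\R^N)\cap L^2$.

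{\it Step 2.} By \eqref{bdry} there is a compact set $K\subseteq\partial\Om\setminus\overline{\dD}$ with $\hn(\dN\setminus K)$ as small as we wish. As $\Om$ is Lipschitz, there is $X\in C_c^\infty(B;\R^N)$ whose outer normal component on $\partial\Om$ is at least $1$ a.e. Let $\psi$ be a smooth function equal to $1$ near $\overline{\dD}$ and to $-1$ near $K$, and let $\Phi_s$ be the flow of $-\psi X$. For small $s>0$,
$$
\Phi_s(\Omb)\cap\overline{\dD}=\emptyset,\qquad\Phi_s(K)\cap\Omb=\emptyset.
$$
The functions $z^s:=z\circ\Phi_s^{-1}$ vanish outside $\Phi_s(\Omb)$. As $s\to0$ we have $\nabla z^s\to\nabla z$ in $L^2$, and
$$
\limsup_{s\to0}\hn(J_{z^s}\cap\Omb)\le\hn(S(z))+\hn(\dN\setminus K).
$$
Fix a small $s$, and approximate $z^s$ by Theorem \ref{density}, with convergence in $L^2$. Multiply the approximations by a fixed cut-off function equal to $1$ on $\Phi_s(\Omb)$ and to $0$ near $\overline{\dD}$. In this way we obtain a compact set $H\subseteq\Omb\setminus\overline{\dD}$, contained in finitely many pieces of $C^1$ hypersurfaces, and a function $\tilde z\in W^{1,\infty}(\Om\setminus H;\R^N)$ vanishing near $\overline{\dD}$. Both $\|e(\tilde z)-e(z)\|$ and $(\hn(H)-\hn(S(z)))^+$ are as small as we wish.

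{\it Step 3.} Let $d$ be the distance from $H$. By \cite[Theorem 2.106]{AFP}, $|\{d<s\}|/2s\to\hn(H)$ as $s\to0$. Choose $q\in C^1([0,T];[0,1])$ with $q(0)=0$, $q(T)=1$ and $I:=\int_0^T(q'^2+(1-q)^2)\,ds$ close to $1$, and extend it by $1$. With $\ell_n:=\sqrt{\eta_n\eps_n}$, set
$$
z_n:=\min\{1,(d/\ell_n-1)^+\}\,\tilde z,\qquad w_n:=q\big((d-2\ell_n)^+/\eps_n\big).
$$
For large $n$ we have $(z_n,w_n)\in\Us(0)\times\Vs$, and $\limsup_nMM_n(w_n)\le I\,\hn(H)$. The set $\{d\le2\ell_n\}$ contributes at most $c\eta_n/\ell_n\to0$ to the bulk energy, and $z_n=\tilde z$ elsewhere. Hence $\alpha_n[w_n]e(z_n)\to e(\tilde z)$.
\end{proof}

The next lemma turns a set whose boundary lies mostly in $\{v_n\le\sigma\}$ into a Sobolev function of negligible bulk energy. We use the Lipschitz truncation of \cite{AF}, and select the level by averaging, as in \cite{DMS}.

\begin{lemma}\label{diffuse}
Let $O\Subset\Om'$ be open, $K\subseteq O$ compact, and $0<\sigma<1/4$. Let $v_n\in\Vs$, and let $E_n\subseteq\Om$ be sets of finite perimeter, with
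$$
MM_n(v_n)\le M,\qquad\int_{O\cap\partial^*E_n}(v_n-\sigma)^+\,d\hn\le M\sigma.
$$
Then there are $w_n\in\Vs$ with $w_n\le v_n$, and Lipschitz functions $\chi_n:\R^N\to[0,1]$ vanishing outside $\Om$, such that $\chi_n-1_{E_n}\to0$ in measure in $K$,
$$
\int_K(\eta_n+w_n^2)|\nabla\chi_n|^2\,dx\to0,\qquad\limsup_n\big[MM_n(w_n)-MM_n(v_n)\big]\le\frac{cM}{|\log\sigma|}.
$$
Here $c$ depends only on $\Om$.
\end{lemma}

\begin{proof}
Fix $\psi\in C_c^\infty(O;[0,1])$ with $\psi=1$ on $K$. We take $n$ so large that $|\nabla\psi|\le1/\eps_n$ and that $\supp\psi$ is at distance more than $4\eps_n$ from $\partial O$. We drop the index $n$. Let
$$
\hat v:=T_\sigma v,\qquad f:=(2\cdot1_E-1)\hat v\in BV(O).
$$
Then $|f|=\hat v$, $f=-1$ outside $\Om$, and $|Df|\le|\nabla\hat v|\,dx+2\hat v\,\hn\res\partial^*E$ in $O$.

Let $m_1$ and $m_2$ be the Hardy-Littlewood maximal functions of $|\nabla\hat v|1_O$ and of the measure $\hat v\,\hn\res(O\cap\partial^*E)$. By the $L^2$ maximal inequality,
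$$
\int_1^{\sigma^{-1/2}}\Lambda^2\,|\{\eps m_1>\Lambda\}|\,\frac{d\Lambda}\Lambda\le\eps^2\int_{\R^N}m_1^2\,dx\le cM\eps.
$$
So there is $\Lambda\in[1,\sigma^{-1/2}]$ with $\Lambda^2|\{\eps m_1>\Lambda\}|\le cM\eps/|\log\sigma|$. The weak $L^1$ inequality gives $\Lambda^2|\{\eps m_2>\Lambda\}|\le cM\eps\sigma\Lambda\le cM\eps\sqrt\sigma$. Let $G$ be the set of Lebesgue points of $f$ in $\supp\psi$ at which $m_1,m_2\le\Lambda/\eps$, and let $X:=\supp\psi\setminus G$. Then
\begin{equation}\label{badset}
\Lambda^2|X|\le\frac{cM\eps}{|\log\sigma|}.
\end{equation}
By Poincar\'e's inequality (see \cite[Lemma 3.81]{AFP}),
$$
\rho^{-N}\int_{B_\rho(x)}|f-f(x)|\,dy\le c\rho\Lambda/\eps\qquad\text{for }x\in G,\ \rho\le4\eps.
$$
Since also $|f|\le1$, it follows that $f$ is $c\Lambda/\eps$-Lipschitz on $G$. Moreover $|B_\rho(x')\setminus\Om|\ge c\rho^N$ for all $x'\notin\Om$ and $\rho\le1$. Therefore $|f(x)+1|\le c|x-x'|\Lambda/\eps$ for $x\in G$ and $x'\notin\Om$. Consequently there is a $c\Lambda/\eps$-Lipschitz function $\tilde f:\R^N\to[-1,1]$ equal to $f$ on $G$ and to $-1$ outside $\Om$. We define
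$$
\tilde w:=\hat v\wedge(|\tilde f|+1-\psi),\qquad w:=T_\sigma\tilde w,\qquad\chi:=1\wedge(\tilde f^+/\sigma).
$$
Then $w\in\Vs$, $w\le v$, and $\chi=0$ outside $\Om$. Since $\tilde w=\hat v$ a.e.\ outside $X$,
$$
MM_n(\tilde w)\le MM_n(\hat v)+c\Lambda^2|X|/\eps.
$$
With \eqref{trunc} and \eqref{badset}, this gives the bound on $MM_n(w)-MM_n(v)$.

We have $\chi=1_E$ a.e.\ on $G\cap\{\hat v\ge\sigma\}$, and the measure of the rest of $K$ tends to $0$. Finally, at a.e.\ point of $K$ where $\nabla\chi\ne0$ we have $\tilde w\le|\tilde f|<\sigma$, and so $w=0$. Hence
$$
\int_K(\eta+w^2)|\nabla\chi|^2\,dx\le\frac{c\,\eta\Lambda^2}{\sigma^2\eps^2}\,|\{\tilde w<\sigma\}|\le\frac{cM}{\sigma^3}\,\frac\eta\eps\to0.\qedhere
$$
\end{proof}

At points of $\dD$ we need separating sets which are contained in $\Om$.

\begin{lemma}\label{inside}
Let $x\in\dD$ be a point where $\partial\Om$ is differentiable, with inner normal $\nu$, and let $0<\sigma<1/4$. For $r$ small enough we have $V^+\subseteq\Om$ and $V^-\cap\Omb=\emptyset$, and every set $E_n$ satisfying \eqref{sep} also satisfies
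$$
\hn(\partial^*(E_n\setminus\Om))\le c(\Om)\,\sigma r^{N-1}.
$$
\end{lemma}

\begin{proof}
The first assertions follow from differentiability. Let $Y:=E_n\setminus\Om$, so that $Y\subseteq B_r(x)\cap\{|h|\le\sigma\}$. Since $v_n=1$ outside $\Omb$, \eqref{sep} gives
$$
\hn(\partial^*Y\setminus\Omb)\le2\sigma r^{N-1}+\hn(\partial B_r(x)\cap\{|h|\le\sigma\})\le c\sigma r^{N-1}.
$$
On $\partial^*Y\cap\partial\Om$, the outer normal $\nu_Y$ of $Y$ is a.e.\ the inner normal of $\Om$. As $\partial\Om$ is a Lipschitz graph near $x$, there is a unit vector $\zeta$ with $\zeta\cdot\nu_Y\ge c(\Om)>0$ on this set. The identity $\int_{\partial^*Y}\zeta\cdot\nu_Y\,d\hn=0$ then gives $\hn(\partial^*Y\cap\partial\Om)\le c\,\hn(\partial^*Y\setminus\Omb)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{transfer}]
Fix $\sigma\in\,]0,1/4[$. The constants $c$ below may depend on $\Om$, $\C$, $C$ and $\hn(J_z)$, but not on $\sigma$. By a diagonal argument, it suffices to prove both conclusions up to an error $c/|\log\sigma|$.

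{\it Step 1: the covering.} For fixed $\sigma$, all the caps $V^\pm$ are similar to one another. We apply Theorem \ref{small}(b) in a cap, subtract a rigid motion, extend by means of Korn's inequality, and add the rigid motion back. This gives a constant $K_\sigma\ge1$, independent of $x,\nu,r$, with the following property. Whenever $B_r(x)\subseteq B$, there are $z^\pm\in H^1(B_r(x);\R^N)$ and $\omega^\pm\subseteq V^\pm$ such that $z=z^\pm$ in $V^\pm\setminus\omega^\pm$ and
\begin{equation}\label{caps}
\hn(\partial^*\omega^\pm)\le K_\sigma\hn(J_z\cap V^\pm),\qquad\int_{B_r(x)}|e(z^\pm)|^2\,dy\le K_\sigma\int_{V^\pm}|e(z)|^2\,dy.
\end{equation}
Let $\Sigma:=S(z)\cap\Gamma$, and let $U\Subset B$ be an open neighborhood of $\Sigma\cap\Omb$ with $K_\sigma\int_U|e(z)|^2\,dx\le\sigma^2$.

At $\hn$-a.e.\ $x\in\Sigma$, the set $\Sigma$ has density one, $J_z$ has an approximate tangent plane with normal $\nu$, and $(v_n)$ separates in the direction $\nu$. If $x\in\dD$, we may also assume that $\partial\Om$ is differentiable at $x$ with inner normal $\nu$. By the Vitali-Besicovitch theorem there are finitely many balls $B^i=B_{r_i}(x_i)$ centered at such points, with disjoint closures contained in $U\cap\Om'$, such that:
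\begin{itemize}
\item[1.] $\hn(\Sigma\setminus\bigcup_iB^i)\le\sigma$ and $\sum_ir_i^{N-1}\le c$;
\item[2.] $\hn(J_z\cap\partial B^i)=0$ and $K_\sigma\hn(J_z\cap V_i^\pm)\le\sigma r_i^{N-1}$;
\item[3.] for all large $n$ there is a set $E_n^i$ satisfying \eqref{sep} in $B^i$;
\item[4.] either $\overline{B^i}\subseteq\Om$, or $x_i\in\dD$ and Lemma \ref{inside} holds in $B^i$.
\end{itemize}
Here $h_i$, $V_i^\pm$, $z_i^\pm$, $\omega_i^\pm$ are the objects associated with $B^i$. If $x_i\in\dD$, we take $z_i^-=0$ and $\omega_i^-=\emptyset$.

Choose slightly larger concentric balls $\tilde B^i\Subset\Om'$, still disjoint, and set
$$
E_n:=\Om\cap\bigcup_iE_n^i,\qquad O:=\bigcup_i\big(\tilde B^i\cap\{h_i<3\sigma\}\big).
$$
Then $V_i^+\subseteq E_n$ and $V_i^-\cap E_n=\emptyset$. The part of $O\cap\partial^*E_n$ on $\partial B^i$ lies in $\{|h_i|\le3\sigma\}$. So \eqref{sep} and Lemma \ref{inside} give
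\begin{equation}\label{sumsep}
\int_{O\cap\partial^*E_n}(v_n-\sigma)^+\,d\hn\le c\sigma.
\end{equation}

{\it Step 2: removing the jump from the balls.} Let $\zeta:\R\to[0,1]$ be smooth, with $\zeta=1$ on $]-\infty,\sigma]$ and $\zeta=0$ on $[2\sigma,\infty[$. Define
$$
z^0:=\zeta(h_i)z_i^-+(1-\zeta(h_i))z_i^+\ \text{ in }B^i,\qquad z^0:=z\ \text{ elsewhere}.
$$
Then $z^0\in AD(0)$, since in a ball centered on $\dD$ the complement of $\Om$ lies in $\{h_i\le\sigma\}$. The function $z^0$ has no jump inside $B^i$. Its jump on $\partial B^i$ is contained, up to a null set, in $\{|h_i|\le2\sigma\}\cup\partial^*\omega_i^+\cup\partial^*\omega_i^-$. By \eqref{caps} and properties 1 and 2,
\begin{equation}\label{jumpz0}
\hn(S(z^0))\le\hn(S(z)\setminus\Gamma)+c\sigma.
\end{equation}
Let $y_i:=\zeta(h_i)(z_i^+-z_i^-)$. In $B^i$, the field $e(z^0)+1_{E_n}e(y_i)$ equals $e(z_i^+)$ on $E_n$ and $e(z_i^-)$ outside $E_n$. Choose $\phi_i\in C_c^\infty(\tilde B^i;\R^N)$ so close to $z_i^+-z_i^-$ in $H^1(B^i)$ that
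$$
y:=\sum_i\zeta(h_i)\phi_i\in C_c^\infty(O;\R^N)
$$
satisfies $\sum_i\int_{B^i}|e(y-y_i)|^2\,dx\le\sigma^2$. By \eqref{caps} and the choice of $U$,
\begin{equation}\label{strainz0}
\|e(z^0)+1_{E_n}e(y)-e(z)\|\le c\sigma.
\end{equation}

{\it Step 3: conclusion.} Let $(z_n^0,w_n^0)$ be given by Lemma \ref{static} for $z^0$. In view of \eqref{sumsep}, let $(\chi_n,w_n^1)$ be given by Lemma \ref{diffuse} with $K=\supp y$. Set
$$
z_n:=z_n^0+\chi_ny\in\Us(0),\qquad w_n:=w_n^0\wedge w_n^1\in\Vs.
$$
Then $w_n\le v_n$. By \eqref{mm} and \eqref{jumpz0},
$$
\limsup_n\big[MM_n(w_n)-MM_n(v_n)\big]\le\hn(S(z)\setminus\Gamma)+\frac c{|\log\sigma|}.
$$
The quotient $\alpha_n[w_n]/\alpha_n[w_n^0]$ is at most $1$ and tends to $1$ in measure. Hence $\alpha_n[w_n]e(z_n^0)\to e(z^0)$ in $L^2(\Om)$. By Lemma \ref{diffuse}, and since $y$ is smooth, $\alpha_n[w_n]e(\chi_ny)-1_{E_n}e(y)\to0$ in $L^2(\Om)$. So \eqref{strainz0} gives $\limsup_n\|\alpha_n[w_n]e(z_n)-e(z)\|\le c\sigma$.
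\end{proof}

\section{Proof of Theorem \ref{korn}}\label{seckorn}

By Theorem \ref{density}, after increasing $M$ and decreasing $\delta$, we may assume that $J:=J_u$ is closed in $B_2$ and that $e(u)$ is bounded. Dividing $u$ by $\kappa$, we may assume that $\kappa=1$. In this section $c$ depends only on $N$ and $p$, and $\alpha:=1-1/p>0$.

\vskip10pt
{\it Good and marked cubes.} Let $r_k:=2^{-k}$. A \emph{cube of level $k$} is a half-open dyadic cube of side $r_k$ which meets $B_1$. We only use levels $k\ge k_0$, where $k_0\ge1$ is chosen below. We denote by $Q^*$ the open cube with the same center as $Q$ and five times its side. Two cubes are \emph{neighbors} if their closures meet and their levels differ by at most $1$. In this case each of them is contained, up to a null set, in the enlargement of the other.

We call a cube $Q$ of level $k$ \emph{good} if
$$
\hn(J\cap Q^*)+\int_{Q^*}|e(u)|^p\,dx\le\theta r_k^{N-1},
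$$
and \emph{bad} otherwise. For a good cube $Q$, Theorem \ref{small}(a) in $Q^*$ gives a rigid motion $a_Q$ and a set $\omega_Q$ with
\begin{equation}\label{goodcube}
|\omega_Q|\le cr_k\hn(J\cap Q^*),\qquad\int_{Q^*\setminus\omega_Q}|u-a_Q|^p\,dx\le cr_k^{N+p-1}.
\end{equation}
We fix $\theta=\theta(N,p)\le1$ so small that $|\omega_Q|\le|Q|/4$. If $Q$ and $Q'$ are good neighbors, then both estimates \eqref{goodcube} apply on at least half of the larger cube. By \eqref{affine}, if $Q$ has level $k$,
\begin{equation}\label{link0}
\|a_Q-a_{Q'}\|_{L^\infty(Q)}\le cr_k^\alpha.
\end{equation}

There are at most $c(M+1)r_k^{1-N}$ bad cubes of level $k$. Let $X_0$ be the union of the bad cubes of all levels and of the sets $\omega_Q$ with $Q$ good of level $k_0$. Then $|X_0|\le c(M+1)r_{k_0}$. We fix $k_0=k_0(N,p,M,\delta)$ so large that all the cubes $Q^*$ lie in $B_2$ and
\begin{equation}\label{X0}
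|X_0|\le\delta/3.
\end{equation}
A good cube is \emph{marked} if it has level $k_0$ or is a neighbor of a bad cube. The number of marked cubes of level $k$ is at most $C_0r_k^{1-N}$, where $C_0=C_0(N,p,M,\delta)$.

Let $L\ge5^N$ be a large number, to be chosen later, and set
$$
L_k:=Lk^2,\qquad R_k:=3\sqrt N\sum_{l\ge k}L_lr_l\le cL_kr_k.
$$
Note that $\sum_k1/L_k\le2/L\le1$. For $Q$ of level $k$, let $D_Q$ be the closed ball of radius $R_k$ with the same center as $Q$. By \eqref{link0}, for good neighbors $Q,Q'$ with $Q$ of level $k$,
\begin{equation}\label{link}
\|a_Q-a_{Q'}\|_{L^\infty(D_Q)}\le cL_kr_k^\alpha.
\end{equation}

\vskip10pt
{\it Removing the hinges.} Consider an ordered pair $(Q,Q')$ of marked cubes of the same level $k$, with $Q'\subseteq D_Q$ and $a_Q\ne a_{Q'}$. Its \emph{hinge} is the compact convex set
$$
Z_{Q,Q'}:=\Big\{x\in D_Q:\ |a_Q(x)-a_{Q'}(x)|\le L_k^{-2N}\|a_Q-a_{Q'}\|_{L^\infty(D_Q)}\Big\}.
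$$
Let $U$ be the set of points of $B_1\setminus J$ which belong to no hinge.

\begin{lemma}\label{hinges}
The balls $D_Q$, with $Q$ marked, form a locally finite family in $B_1\setminus J$. The set $U$ is open, and $B_1\cap\partial U\subseteq J\cup\bigcup_Z\partial Z$. Moreover, summing over all hinges,
$$
\sum_Z\hn(\partial Z)\le\frac{cC_0}L,\qquad\sum_Z|Z|\le c\Big(\frac{C_0}L\Big)^{\frac N{N-1}}.
$$
\end{lemma}

\begin{proof}
Since $e(u)$ is bounded, $Q^*$ meets $J$ for every bad cube $Q$ of sufficiently high level. As $R_k\to0$, the local finiteness follows, and with it the assertions on $U$.

Let $Z=Z_{Q,Q'}$ be a hinge of level $k$ which contains a point $\bar x$. Put $b:=a_Q-a_{Q'}$, $\beta:=\|b\|_{L^\infty(D_Q)}$ and $\epsilon:=L_k^{-2N}$. Let $s$ be the operator norm of $\nabla b$. Then $\beta\le\epsilon\beta+2R_ks$, so that $0<\beta\le4R_ks$. Since $\nabla b$ is skew-symmetric, its largest singular value has multiplicity at least two. Hence there is an orthogonal projection $\pi$ of rank two with $|\nabla b\,y|\ge s|\pi y|$ for all $y$. For $x\in Z$ we obtain
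$$
s\,|\pi(x-\bar x)|\le|b(x)-b(\bar x)|\le2\epsilon\beta\le8\epsilon R_ks.
$$
So $Z$ lies in a box with two sides of length $16\epsilon R_k$ and the others of length $4R_k$. By convexity, $\hn(\partial Z)\le c\epsilon R_k^{N-1}\le cL_k^{-N-1}r_k^{N-1}$. There are at most $cC_0r_k^{1-N}L_k^N$ hinges of level $k$, so their boundaries have total measure at most $cC_0/L_k$. We sum over $k$. The bound on the volumes follows from the isoperimetric inequality.
\end{proof}

\vskip10pt
{\it Rigidity of chains.} The next lemma is the core of the proof.

\begin{lemma}\label{chain}
Let $Q_0,\dots,Q_m$ be distinct marked cubes, each meeting $U$, such that consecutive cubes are neighbors. Assume that for every $k$ at most $L_k$ of them have level $k$, and that $Q_0$ and $Q_m$ have level $k_0$. Then
$$
\|a_{Q_0}-a_{Q_m}\|_{L^\infty(Q_m)}\le C_1,
$$
where $C_1$ depends only on $N$, $p$ and $L$.
\end{lemma}

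\begin{proof}
Write $a_i:=a_{Q_i}$, let $k(i)$ be the level of $Q_i$, and fix $x_i\in Q_i\cap U$. The definition of $R_k$ has the following consequence.
\begin{itemize}
\item[($*$)] If consecutive cubes $Q_i,\dots,Q_j$ all have level at least $k$, and $Q$ is one of them with level exactly $k$, then $D_Q$ contains all of them and all their neighbors.
\end{itemize}
Indeed, their union has diameter at most $R_k/3$, and each neighbor has diameter at most $2R_k/3$.

An \emph{excursion of level $k$} is an interval of indices $[i,j]$, possibly with $i=j$, such that $k(i)=k(j)=k$ and $k(h)\ge k$ for all $h\in[i,j]$. Its \emph{defect} and its \emph{weight} are
$$
\Delta[i,j]:=\|a_i-a_j\|_{L^\infty(D_{Q_i})},\qquad W[i,j]:=\sum_{h=i}^jL_{k(h)}^{-2}\le\sum_l\frac1{L_l}\le1.
$$
For an integer $s\ge0$, let $t_s(k)$ be the largest defect of an excursion of level $k$ and weight at most $2^{-s}$. We set $t_s(k):=0$ if there is no such excursion. In particular
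\begin{equation}\label{vanish}
t_s(k)=0\quad\text{if }L_k^2<2^s.
\end{equation}
We claim that
\begin{equation}\label{recursion}
t_s(k)\le2L_k^{2N}\sum_{l\ge k}\big(t_{s+1}(l)+cL_lr_l^\alpha\big).
\end{equation}
Let $[i,j]$ be an excursion of level $k$ and weight at most $2^{-s}$, with $a_i\ne a_j$. Choose a weighted median $h\in[i,j]$, that is, an index such that the indices of $[i,j]$ before $h$ and those after $h$ each have total weight at most $2^{-s-1}$. By ($*$), $Q_j$ and $x_h$ lie in $D_{Q_i}$. Since $x_h\in U$, the point $x_h$ is not in the hinge $Z_{Q_i,Q_j}$. Therefore
\begin{equation}\label{nohinge}
\Delta[i,j]\le L_k^{2N}\big(|a_i(x_h)-a_h(x_h)|+|a_h(x_h)-a_j(x_h)|\big).
\end{equation}
Suppose that $i<h$. We split $[i,h-1]$ into consecutive excursions $[i_l,j_l]$ of levels $l=k,k+1,\dots$, as follows. Start with $i_k:=i$. Given $i_l$ of level $l$, with all levels in $[i_l,h-1]$ at least $l$, let $j_l$ be the last index of level $l$ in $[i_l,h-1]$. If $j_l=h-1$ we stop. Otherwise $i_{l+1}:=j_l+1$ has level $l+1$, all levels in $[i_{l+1},h-1]$ are at least $l+1$, and we continue. Then
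$$
a_i-a_h=\sum_l\big[(a_{i_l}-a_{j_l})+(a_{j_l}-a_{j_l+1})\big].
$$
Each $[i_l,j_l]$ has weight at most $2^{-s-1}$. By ($*$) applied to $Q_{i_l},\dots,Q_{h-1}$, the point $x_h$ belongs to $D_{Q_{i_l}}\cap D_{Q_{j_l}}$. Using \eqref{link} we get
$$
|a_i(x_h)-a_h(x_h)|\le\sum_{l\ge k}\big(t_{s+1}(l)+cL_lr_l^\alpha\big).
$$
The same bound holds for the other term in \eqref{nohinge}, by splitting $[h+1,j]$ starting from the right. This proves \eqref{recursion}.

Now put $q_k:=L_k^{2N+1}$ and $S_s:=\sum_kq_k^s\,t_s(k)$. The chain is finite, so these sums are finite and $S_s=0$ for large $s$. Since $L_l\ge2l$, we have $\sum_{k\le l}2L_k^{2N}q_k^s\le q_l^{s+1}$. By \eqref{vanish}, only levels with $L_k^2\ge2^s$ contribute to $S_s$. Hence \eqref{recursion} gives
$$
S_s\le S_{s+1}+c\sum_{l:\ L_l^2\ge2^s}q_l^{s+1}L_lr_l^\alpha.
$$
Summing over $s\ge0$ we find
$$
S_0\le c\sum_{l\ge1}L_l\,2^{-\alpha l}\sum_{0\le s\le2\log_2L_l}q_l^{s+1}\le c\sum_{l\ge1}2^{-\alpha l}\exp\big(c\log^2(Ll^2)\big)=:C_1<\infty.
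$$
Finally, $[0,m]$ is an excursion of level $k_0$, and $Q_m\subseteq D_{Q_0}$. So the quantity to be estimated is at most $t_0(k_0)\le S_0$.
\end{proof}

\vskip10pt
{\it From paths to chains.} Let $k(Q)$ be the level of $Q$, and define
$$
\varrho:=\sum_{Q\text{ marked}}\frac{1_{Q^*}}{L_{k(Q)}r_{k(Q)}}.
$$
The sum is locally finite in $U$, and
\begin{equation}\label{rho}
\int_U\varrho\,dx\le\frac{cC_0}L.
\end{equation}
Let $G$ be the set of points of $U$ which belong to no bad cube. For $x\in B_1$, let $Q_k(x)$ be the cube of level $k$ which contains $x$.

We use the Hex theorem \cite{Ga} in the following form. Call two sites of $\mathbb Z^2$ adjacent if they differ by at most $1$ in each coordinate. If the sites of a rectangle are colored black or white, then there is a path of adjacent white sites from the first column to the last, or a path of adjacent black sites from the first row to the last.

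\begin{lemma}\label{path}
Let $x,x'\in G$ be joined by a polygonal path $\gamma$ in $U$ with $\int_\gamma\varrho\,ds<1$. Then
$$
|a_{Q_{k_0}(x)}(x')-a_{Q_{k_0}(x')}(x')|\le C_1.
$$
\end{lemma}

\begin{proof}
First, $\gamma$ meets at most $L_k$ marked cubes of level $k$. Indeed, if $\gamma\subseteq Q^*$ for some $Q$ of level $k$, then $\gamma$ meets at most $5^N\le L_k$ cubes of this level. Otherwise each marked cube of level $k$ met by $\gamma$ contributes at least $1/L_k$ to $\int_\gamma\varrho\,ds$.

Since $\gamma$ is a compact subset of $B_1\setminus J$ and $e(u)$ is bounded, there is $k_1>k_0$ such that all cubes of level $k_1$ meeting $\gamma$ are good. Choose points $y_0,\dots,y_q$ on $\gamma$, with $q\ge3$, $|y_{i+1}-y_i|<r_{k_1}$, $y_0=y_1=x$ and $y_{q-1}=y_q=x'$. To the site $(i,k)$ of the rectangle $\{0,\dots,q\}\times\{k_0,\dots,k_1\}$ we associate the cube $Q_k(y_i)$. Adjacent sites correspond to equal or neighboring cubes.

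We color white the two corners $(0,k_0)$ and $(q,k_0)$, and the sites with $0<i<q$ whose cube is marked. All other sites are black. The cubes of the two corners are marked too, since $x,x'\in G$.

Suppose that a black path joins the row $k_0$ to the row $k_1$. Its first cube is bad, because good cubes of level $k_0$ are marked, and its last cube is good. Consider the first site of the path whose cube is good. This cube is a neighbor of a bad cube, so it is marked. The site is not in column $0$ or $q$, because the columns $0,1,q-1,q$ contain only good cubes. Hence the site is white, a contradiction.

So a white path joins column $0$ to column $q$, and it must go from $(0,k_0)$ to $(q,k_0)$. After erasing loops, the corresponding cubes form a chain of distinct marked cubes from $Q_{k_0}(x)$ to $Q_{k_0}(x')$, in which consecutive cubes are neighbors. All of them meet $\gamma$. Lemma \ref{chain} applies and gives the conclusion.
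\end{proof}

\begin{proof}[Proof of Theorem \ref{korn}]
Let $Q^1,\dots,Q^m$ be the good cubes of level $k_0$. Then $m\le c\,2^{Nk_0}$, a bound which does not depend on $L$. For $x\in U$ set
$$
f_j(x):=1\wedge\inf\Big\{\int_\gamma\varrho\,ds:\ \gamma\text{ is a polygonal path in }U\text{ from }Q^j\cap G\text{ to }x\Big\},
$$
with $\inf\emptyset=\infty$. The function $f_j$ is locally Lipschitz in $U$, and $|\nabla f_j|\le\varrho$ a.e. By the coarea formula and \eqref{rho}, there is $s_j\in\,]0,1[$ such that $Y_j:=\{x\in U:f_j(x)<s_j\}$ satisfies $\hn(U\cap\partial^*Y_j)\le cC_0/L$. Since $\hn(\partial U)<\infty$ by Lemma \ref{hinges}, $Y_j$ has finite perimeter. Define
$$
P_j:=Y_j\setminus\bigcup_{i<j}Y_i,\quad a_j:=a_{Q^j}\quad(1\le j\le m),\qquad P_0:=B_1\setminus\bigcup_jY_j,\quad a_0:=0.
$$
By Lemma \ref{hinges},
$$
\hn\Big(\Big(B_1\cap\bigcup_j\partial^*P_j\Big)\setminus J\Big)\le\frac{c(m+1)C_0}L.
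$$
We now fix $L=L(N,p,M,\delta)$ so large that the right-hand side is at most $\delta$ and the hinges have total volume at most $\delta/3$. This gives the first inequality in \eqref{kornineq}.

Let $x'\in U\setminus X_0$. Then $x'\in G$, and $Q_{k_0}(x')=Q^i$ for some $i$. Since $f_i(x')=0$, the point $x'$ belongs to $P_j$ for some $j\ge1$. As $f_j(x')<1$, Lemma \ref{path} gives
$$
|u(x')-a_j(x')|\le|u(x')-a_{Q^i}(x')|+C_1.
$$
By \eqref{goodcube} and Chebyshev's inequality, there is $C_2=C_2(N,p,\delta)$ such that the first term on the right exceeds $C_2$ only on a subset of $U\setminus X_0$ of measure at most $\delta/3$. Moreover $|B_1\setminus(U\setminus X_0)|\le2\delta/3$, by \eqref{X0} and the choice of $L$. This proves the second inequality in \eqref{kornineq}, with any $C\ge\max\{C_1+C_2,\,c\,2^{Nk_0}+1\}$.
\end{proof}

\section{A final remark}

Theorem \ref{mainthm} is stated for the vectorial problem. Its proof also applies to the antiplanar problem of \cite{Gi}, with $e(u)$ replaced by $\nabla u$ and $GSBD^2$ by $GSBV^2$. We only indicate the changes. The scalar forms of Theorem \ref{compact}, Theorem \ref{small}(b) and Proposition \ref{limitcut} follow by applying these results to the vector fields $ue_1,\dots,ue_N$, together with Korn's inequality in the case of Theorem \ref{small}(b). In Lemma \ref{static}, Step 1 is replaced by a truncation, and Theorem \ref{density} by the density theorem of \cite{CT}. Thus, under \eqref{bdry}, the boundedness of $g$, its approximation by continuous data and the exceptional set of times can be dispensed with in the antiplanar case as well.

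Like \cite{Gi} and \cite{FS}, we do not impose a non-interpenetration condition on the crack lips. The competitors built in Section \ref{sectransfer} need not respect such a condition, and we make no claim about that case.

\end{document}
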